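\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\E}{\operatorname{\bf E}}
\renewcommand{\Pr}{\operatorname{\bf Pr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}

\begin{document}

\title{Finding the logarithm in increasing subsequences of random walks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the power of the logarithm in the expected length of the longest weakly increasing subsequence of a simple random walk, and of a Gaussian random walk.

For $n$ steps of mean zero and finite positive variance, Angel, Balka and Peres showed that this length is $n^{1/2+o(1)}$, and asked whether the correction to $\sqrt n$ is at most a power of $\log n$. Simulations have since suggested that the true order is $\sqrt n\log n$.

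We answer their question affirmatively, and show that the suggested order is incorrect. The expected length is $\sqrt n(\log n)^{3/2+o(1)}$ for simple random walk, and $\sqrt n(\log n)^{3/4+o(1)}$ for Gaussian steps. The proof tests a subsequence against local detours at every scale. To analyze one test, we cut a Markov chain at a pivot and reverse one of the two pieces, a step resembling one in the argument of Chikina, Frieze and Pegden for local outliers.
\end{abstract}

\section{Introduction}

A basic measure of the upward trend in a sequence of numbers is the length of its longest increasing subsequence. For $n$ independent samples from a continuous distribution, the expected length is asymptotic to $2\sqrt n$ \cite{LoSh,VK}. The tools behind this result need all orderings of the samples to be equally likely, and much less is known for dependent sequences.

The first dependent sequence one would like to understand is a random walk $S_0=0,S_1,\dots,S_n$ with independent, identically distributed steps. We write $L_n$ for the largest $m$ such that $S_{t_1}\le\dots\le S_{t_m}$ for some $0\le t_1<\dots<t_m\le n$. (Throughout the paper, ``increasing'' allows ties.) Angel, Balka and Peres \cite{ABP} proved that $\E L_n=n^{1/2+o(1)}$ when the steps have mean zero and finite positive variance, and that $\E L_n\ge c\sqrt n\log n$ for simple random walk. They asked whether the factor $n^{o(1)}$ can be replaced by a power of $\log n$. We know of no improvement to either bound. Numerical studies \cite{Men,BSH,MSH} led to the conjecture that the order is $\sqrt n\log n$ for walks of finite variance, and in particular for Gaussian steps.

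Our main result identifies the power of the logarithm for simple random walk.

\begin{theorem}\label{t.simple}
There are constants $c,C>0$ such that, for simple random walk and all large $n$,
\[
c\sqrt n\,(\log n)^{3/2}\le \E L_n\le C\sqrt n\,(\log n\,\log\log n)^{3/2}.
\]
\end{theorem}

The long subsequences come from repeated use of the following local improvement.

\begin{center}
\framebox{\parbox{.94\linewidth}{\textbf{The detour test:} Suppose that a subsequence takes $v$ terms from each of $2b$ consecutive levels, and let $\gamma=\lfloor v^{1/3}\rfloor$. Try instead to take $v+\gamma-\gamma^2$ terms from each of the lower $b$ levels, and $v+\gamma+\gamma^2$ from each of the upper $b$. If the detour finishes sooner than the original, keep it.}}
\end{center}

A successful test gains an average of $\gamma$ terms per level at no cost in time. For large $v$, the chance of success is bounded below, whatever the value of $b$. Thus $v$ should grow by about $v^{1/3}$ at each dyadic scale, reaching order $(\log n)^{3/2}$ when the scales run out. The upper bound says that no other strategy does much better, because no subsequence can contain too many improbable detours. We do not know whether its factor $(\log\log n)^{3/2}$ can be removed.

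Our analysis of the test bears a resemblance to the work of Chikina, Frieze and Pegden \cite{CFP} on outliers in reversible Markov chains. They cut a trajectory at a pivot, note that the two pieces are conditionally independent, and reverse one piece so that both are described by the same chain. No mixing is involved. We also cut a chain and reverse one piece. Our chain is indexed by the \emph{levels} of the walk, and records the lead of one subsequence over another. Cutting it at the middle level turns the detour test into a comparison of two independent sums of geometric variables (Lemma \ref{l.pivot}). Both bounds in Theorem \ref{t.simple} rest on that comparison.

In the Supplement, we deduce that the exponent is halved for Gaussian steps, where ties are not available. Thus $\sqrt n\log n$ is too small for one of the two standard walks, and too large for the other.

\begin{theorem}\label{t.gauss}
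There are constants $c,C>0$ such that, for standard Gaussian steps and all large $n$,
\[
c\sqrt n\,(\log n)^{3/4}\le \E L_n\le C\sqrt n\,(\log n\,\log\log n)^{3/4}.
\]
\end{theorem}

The Supplement also contains a cruder comparison of scales, based on martingales, which answers the question of \cite{ABP} for every step distribution they consider.

\begin{theorem}\label{t.general}
If the steps have mean zero and finite positive variance, then $\E L_n\le C\sqrt n\,(\log n)^3$ for all $n\ge2$, where $C$ depends only on the step distribution.
\end{theorem}

A closely related line of work concerns the \emph{up-right matching} of random points in a square, which is governed by a factor $(\log n)^{3/4}$. The lower bound there is due to Shor \cite{Shor}, and the upper bound to Leighton and Shor \cite{LeSh} and to Rhee and Talagrand \cite{RT}. The idea of bending a monotone curve slightly at every scale, while accounting for the squares of the bends, comes from those papers. In our setting there is no fixed plane in which the curves are drawn, since the walk itself determines what a straight line is. Moreover, gains at one scale increase the gains available at the next, which is how $3/4$ becomes $3/2$. For steps with sufficiently heavy tails, even the power of $n$ changes \cite{PP}.

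\section{Definitions}

Until the Supplement, $S$ is simple random walk from $0$, and $\tau_y$ is the time of its first visit to $y$. The letters $c,C$ denote positive constants which may change from line to line.

An \emph{up-step at level $x$} is a step from $x$ to $x+1$. For $x\ge0$, an \emph{$x$-excursion} begins with such a step and lasts until the next visit to $x$. We let $T_x(j)$ be the time at which the $j$th $x$-excursion begins. A sequence of up-steps is \emph{increasing} if its levels are increasing in time.

For each $x\ge1$, record heads when the walk leaves $x$ upward, and tails when it leaves $x$ downward. By recurrence this gives an infinite sequence of coins at each level, and all these coins are fair and independent. Let $\Phi_x(u)$ be the number of heads before the $u$th tail at level $x$, with $\Phi_x(0)=0$. Since the $u$th tail ends the $u$th $(x-1)$-excursion, $\Phi_x(u)$ counts the $x$-excursions inside the first $u$ of the $(x-1)$-excursions. The maps $\Phi_x$ are independent copies of a nondecreasing random map $\Phi$, whose increments are independent, with mean $1$ and generating function $f(s)=1/(2-s)$. This is the branching process of Harris \cite{Har}.

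Let $N=2^K$. A \emph{route} is a sequence of integers $w_0=0,w_1,\dots,w_N$ such that
\[
a_x:=w_x-\Phi_x(w_{x-1})\ge0\qquad(1\le x\le N).
\]
Its \emph{yield} is $a_1+\dots+a_N$. Any choice of nonnegative integers $a_x$ determines a route.

For $0\le k\le K$, the \emph{blocks of generation $k$} are the $2^k$ intervals $(x,x+N2^{-k}]$ which partition $(0,N]$. We call the endpoints of a block its \emph{bottom} and \emph{top}. If $k<K$, the lower and upper halves of a block $B$ are written $B'$ and $B''$.

For integers $p,v\ge0$, let $\ell_B(p,v)$ be the result of applying to $p$ the maps $u\mapsto\Phi_y(u)+v$, for the integers $y\in B$ in increasing order. We think of this as the endpoint of a \emph{line of slope $v$} from $p$. It is nondecreasing in $p$ and $v$, and is at least $v$. The detour $(v',v'')$ \emph{undercuts} the slope $v$, on $B$ and from $p$, if
\[
\ell_{B''}\bigl(\ell_{B'}(p,v'),v''\bigr)<\ell_B(p,v).
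\]

Finally, a \emph{plan of depth $k$} assigns an integer slope $v(B)\ge0$ to each block of generation at most $k$. It determines \emph{starting points} by
\begin{equation}\label{e.start}
p\bigl((0,N]\bigr)=0,\qquad p(B')=p(B),\qquad p(B'')=\ell_{B'}\bigl(p(B),v(B')\bigr).
\end{equation}
For a fixed plan, $p(B)$ depends only on the coins at levels up to the bottom of $B$.

\section{Translating subsequences into routes}

Routes are the subsequences which take a run of consecutive up-steps from each level in turn. The next two observations make this precise, and show that little is lost by considering only these.

\begin{observation}\label{o.toseq}
Every route gives an increasing sequence of up-steps, with $a_x$ of them at level $x$, all occurring before time $T_N(w_N+1)$.
\end{observation}

\begin{proof}
The $x$-excursion numbered $\Phi_x(w_{x-1})+1$ lies in an $(x-1)$-excursion numbered at least $w_{x-1}+1$. Hence
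\[
T_{x-1}(w_{x-1}+1)<T_x\bigl(\Phi_x(w_{x-1})+1\bigr)\le T_x(w_x+1).
\]
We can therefore take the up-steps at the times $T_x(j)$ with $\Phi_x(w_{x-1})<j\le w_x$.
\end{proof}

\begin{observation}\label{o.toroute}
Suppose that $S_0,\dots,S_{\tau_N}$ has an increasing subsequence of length $L$ with values in $[2,N-1]$. Then some route with $w_N=0$ has yield at least $(L-3N)/2$. Moreover, each $w_x$ is at most the number of $x$-excursions completed by time $\tau_N$.
\end{observation}

\begin{proof}
At least $L-N$ pairs of consecutive terms are tied. If such a pair has value $x$ and times $s<s'$, there is an up-step at level $x$ or $x-1$ during $[s,s')$. Choose one for each pair. Those of the first kind form an increasing sequence, as do those of the second. So we have an increasing sequence of at least $(L-N)/2$ up-steps before $\tau_N$, with levels in $[1,N-1]$.

Choose $0=t_0\le t_1\le\dots\le t_N=\tau_N$ so that its up-steps at level $x$ occur during $[t_{x-1},t_x)$. Let $w_x$ count the $x$-excursions completed by time $t_x$, so that $w_0=w_N=0$. The first $\Phi_x(w_{x-1})$ of the $x$-excursions are complete by time $t_{x-1}$, so $a_x\ge0$. At most $w_x+1$ of them begin before $t_x$. Thus our sequence has at most $a_x+1$ up-steps at level $x$, and we sum over $x$.
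\end{proof}

\section{Proof of Theorem \ref{t.simple}}

\subsection{Cutting at the pivot}

Fix a block of length $2b$, and follow a line and a detour from a common point $p$. Suppose that their positions at level $y-1$ are $u$ and $\tilde u$, with gap $z=u-\tilde u$. Given the coins at levels below $y$, the difference $\Phi_y(u)-\Phi_y(\tilde u)$ is distributed as $\sgn(z)\Phi(|z|)$. The gap is therefore a Markov chain indexed by the levels, and its law does not involve $p$. We write $\rho_b(v;v',v'')$ for the probability that $(v',v'')$ undercuts $v$.

\begin{observation}\label{o.indep}
Fix a plan, and fix a triple $(v;v',v'')$ for each block $B$ in one of its generations $k<K$. The events that the detour undercuts the slope, on $B$ and from $p(B)$, are independent. Their probabilities are the corresponding values of $\rho_b$.
\end{observation}

\begin{proof}
Reveal the coins in increasing order of level. When we reach the bottom of $B$, we know $p(B)$ and the outcomes for all lower blocks. The conditional probability of the event for $B$ is $\rho_b(v;v',v'')$, whatever they are.
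\end{proof}

Next, let $\Phi^*(j)$ be the number of tails before the $j$th head, in the coins defining $\Phi$.

\begin{observation}\label{o.rev}
$\Phi^*$ has the same law as $\Phi$. For $u\ge0$ and $j\ge1$, we have $\Phi(u)\ge j$ if and only if $u>\Phi^*(j)$.
\end{observation}

\begin{proof}
Exchanging heads and tails gives the first claim. Both conditions fail when $u=0$, and otherwise both say that the $j$th head precedes the $u$th tail.
\end{proof}

This lets us run the upper half of the gap chain backward. (The reversal is an instance of Siegmund's duality \cite{Sie}. Related computations for squared Bessel flows appear in \cite{AWY}.) Let $G_m$ be a sum of $m$ independent geometric variables on $\{1,2,\dots\}$ with mean $b$. Let $H_m$ be a sum of $m$ independent geometric variables on $\{0,1,\dots\}$, also with mean $b$. We take the $G$'s to be independent of the $H$'s.

\begin{lemma}\label{l.pivot}
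For integers $0\le d\le v$ and $e\ge0$,
\[
\rho_b(v;v-d,v+e)=\Pr(G_d>H_{e+1}),\qquad \rho_b(v;v+e,v-d)\le\Pr(G_e\le H_{d+1}).
\]
\end{lemma}

\begin{proof}
Consider first the chain $y\mapsto\Phi(y+m)$ started from $0$, with a fresh copy of $\Phi$ at each step. The $j$th iterate of $f$ is
\[
f_j(s)=\frac{1+(j-1)(1-s)}{1+j(1-s)}.
\]
So after $i$ steps the chain has generating function
\begin{equation}\label{e.gf}
\prod_{j=1}^i f_j(s)^m=\bigl(1+i(1-s)\bigr)^{-m}.
\end{equation}
This is the law of a sum of $m$ independent geometric variables on $\{0,1,\dots\}$ with mean $i$.

Now let $z_0=0,z_1,\dots,z_{2b}$ be the position of the line minus that of the detour $(v-d,v+e)$. Since only its law matters, we may generate this chain from independent copies $\Psi_i$ of $\Phi$, by
\[
z_i=\Psi_i(z_{i-1})+d\quad(i\le b),\qquad z_i=\sgn(z_{i-1})\Ps_i(|z_{i-1}|)-e\quad(i>b).
\]
We cut it at the pivot $z_b$. Below the pivot, $z_1-d=0$ and $z_i-d$ follows the chain above with $m=d$. By \eqref{e.gf} with $i=b-1$, the pivot is distributed as $G_d$.

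Above the pivot, set $y_{2b}=0$ and $y_{i-1}=\Psi_i^*(y_i+e+1)$ for $b<i\le2b$. Then
\[
z_i>y_i\iff z_{i-1}>y_{i-1}.
\]
Indeed, this is Observation \ref{o.rev} when $z_{i-1}>0$, and both sides are false otherwise. Hence $z_{2b}>0$ exactly when $z_b>y_b$. The reversed sequence $y_{2b},\dots,y_b$ is again the chain above, now with $m=e+1$, and it uses only $\Psi_{b+1},\dots,\Psi_{2b}$. So $y_b$ is independent of $z_b$ and distributed as $H_{e+1}$. This proves the first formula.

For the second, let $z$ be the position of the detour minus that of the line. This is the same chain with $d$ and $e$ exchanged, and an undercut requires $z_{2b}\le0$.
\end{proof}

For a triple $(v;v',v'')$, put $g=v'+v''-2v$ and $\Delta=|v'-v''|$. Its \emph{surprise} is $g^2/\Delta\in(0,\infty]$ if $g\ge2$, and is $0$ otherwise.

\begin{corollary}\label{c.test}
The following hold uniformly in $b\ge1$.
\begin{enumerate}
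\item[(a)] A triple with surprise $s$ has $\rho_b(v;v',v'')\le e^{-cs}$.
\item[(b)] Let $\gamma=\lfloor v^{1/3}\rfloor$ and $v^\pm=v+\gamma\pm\gamma^2$. For all large $v$, we have $\rho_b(v;v^-,v^+)\ge q:=10^{-3}$.
\end{enumerate}
\end{corollary}

\begin{proof}
After division by $b$, all the geometric variables in Lemma \ref{l.pivot} have mean $1$, and have exponential tails uniformly in $b$.

For (a), assume $g\ge2$. If $v',v''\ge v$, then $\rho_b=0$ by monotonicity. Otherwise the two slopes are $v-d$ and $v+e$, in some order, with $e-d=g$ and $e+d=\Delta\ge g$. In either order, the lemma bounds $\rho_b$ by the probability that a signed sum of $\Delta+1$ normalized geometric variables exceeds its mean by at least $g-1\ge g/2$. Bernstein's inequality bounds this by $e^{-cg^2/\Delta}$.

For (b), take $d=\gamma^2-\gamma$ and $e=\gamma^2+\gamma$. Then $(G_d-H_{e+1})/b$ has mean $-(2\gamma+1)\ge-3\gamma$ and variance at least $e+1\ge\gamma^2$. By the Berry--Esseen theorem it is positive with probability at least $\Pr(Z>3)-O(1/\gamma)$, where $Z$ is standard Gaussian. Finally, $\Pr(Z>3)>0.0013$.
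\end{proof}

\subsection{The lower bound}

For fixed $\alpha$, Taylor's formula gives
\[
\frac{(v^-)^\alpha+(v^+)^\alpha}{2}=v^\alpha+\frac{\alpha(\alpha+1)}2\,v^{\alpha-2/3}+O(v^{\alpha-1}).
\]
The coefficient is $5/9$ for $\alpha=2/3$, and $-1/9$ for $\alpha=-1/3$. We can thus fix an integer $v_*$ such that every $v\ge v_*$ satisfies Corollary \ref{c.test}(b), has $v^->0$, and satisfies
\begin{equation}\label{e.taylor}
\frac{(v^-)^{2/3}+(v^+)^{2/3}}2\ge v^{2/3}+\frac12,\qquad
\frac{(v^-)^{-1/3}+(v^+)^{-1/3}}2\le v^{-1/3}.
\end{equation}
Also fix an integer $r$ with $2^{1-r}\le q/32$.

We build a plan of depth $K$, beginning with slope $v_0=8v_*$ on $(0,N]$. In each generation $k<K$ which is a positive multiple of $r$, we test every block $B$ whose slope $v$ is at least $v_*$. The test succeeds if $(v^-,v^+)$ undercuts $v$ on $B$ from $p(B)$, and in that case $B'$ and $B''$ receive the slopes $v^-$ and $v^+$. In all other cases, both halves of a block inherit its slope.

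By \eqref{e.taylor}, the average of $v(B)^{-1/3}$ over a generation never exceeds $v_0^{-1/3}=\frac12v_*^{-1/3}$. So, whatever the outcomes of the tests, at least half the blocks in each generation have slope at least $v_*$.

Different generations use the same coins, and we deal with this dependence by a union bound. Consider a tested generation $k$. The plan to depth $k$ is determined by at most $2^{k-r+1}$ earlier outcomes, so it belongs to a deterministic list of at most $\exp(q2^k/32)$ plans. For each fixed plan on the list, Observation \ref{o.indep} gives at least $2^{k-1}$ independent tests, each succeeding with probability at least $q$. By the Chernoff bound, fewer than $q2^{k-2}$ succeed with probability at most $\exp(-q2^k/16)$.

Summing over the list and over the tested $k\ge K/2$, we find that with probability $1-o(1)$, the test succeeds on at least a $q/4$ fraction of the blocks in every such generation. By \eqref{e.taylor}, each of these generations raises the average of $v(B)^{2/3}$ by at least $q/8$, and no generation lowers it. Writing $a_x=v((x-1,x])$, we then have
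\[
\frac1N\sum_x a_x^{2/3}\ge cK.
\]
On the other hand, the average slope $m$ never decreases, and by concavity it grows by at most $m^{1/3}$ per generation. Its final value satisfies $m\le v_0+Km^{1/3}$, so $\frac1N\sum a_x\le CK^{3/2}$. H\"older's inequality $\sum a_x^{2/3}\le(\sum\sqrt{a_x})^{2/3}(\sum a_x)^{1/3}$ now gives
\begin{equation}\label{e.lower}
\sum_x\sqrt{a_x}\ge cNK^{3/4},\qquad\text{and hence}\qquad\sum_x a_x\ge cNK^{3/2}.
\end{equation}

It remains to check that the route determined by these $a_x$ finishes in time. We claim that for each block $B$, applying the maps $u\mapsto\Phi_x(u)+a_x$, $x\in B$, to $p(B)$ gives at most $\ell_B(p(B),v(B))$. This is immediate for blocks of length $1$. For a longer block, induction shows that we leave $B'$ at a position at most $p(B'')$. By monotonicity and induction, we then leave $B''$ at a position at most $\ell_{B''}(p(B''),v(B''))$. This equals $\ell_B(p(B),v(B))$ if the halves inherited their slopes, and is smaller if the test succeeded.

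Thus $w_N\le\ell_{(0,N]}(0,v_0)$, which has expectation $v_0N$. In particular, $w_N<8v_0N$ with probability at least $7/8$. Between successive arrivals at $N+1$ from $N$, the walk descends one level and then climbs one level. So $T_N(j)+1$ is distributed as $\tau_{N+2j-1}$. Since $\Pr(\tau_y>t)\le Cy/\sqrt t$ by the reflection principle, there is a constant $C_0$ with $\Pr(T_N(8v_0N)\le C_0N^2)\ge7/8$.

Let $N$ be the largest power of two with $C_0N^2\le n$. By Observation \ref{o.toseq}, we have proved the following, and with it the lower bound in Theorem \ref{t.simple}.

\begin{lemma}\label{l.lower}
For large $n$ there is an $N=2^K\ge c\sqrt n$ such that, with probability at least $1/2$, some increasing sequence of up-steps before time $n$ has level counts $a_1,\dots,a_N$ satisfying \eqref{e.lower}.
\end{lemma}

\subsection{The upper bound}

\begin{lemma}\label{l.upper}
For large $N=2^K$, with probability at least $1-(K+1)N^{-3}$, every route with $w_N=0$ and $\max_xw_x\le N^2$ has yield at most $CN(K\log K)^{3/2}$.
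\end{lemma}

\begin{proof}
We associate a plan of depth $K$ to each such route. Proceeding recursively with \eqref{e.start}, let $v(B)$ be the largest $v$ for which $\ell_B(p(B),v)$ is at most the value of $w$ at the top of $B$. Inductively, $p(B)$ is at most the value of $w$ at the bottom of $B$, so $v=0$ always qualifies. All slopes and starting points are at most $N^2$, and
\[
v\bigl((0,N]\bigr)=0,\qquad v\bigl((x-1,x]\bigr)\ge a_x.
\]
By the maximality of $v(B)$, the detour $(v(B'),v(B''))$ undercuts $v(B)+1$, on $B$ and from $p(B)$. Let $s(B)$ be the surprise of this triple.

With the coins and the route held fixed, choose a level uniformly from $\{1,\dots,N\}$, and write $\langle\cdot\rangle$ for the average over this choice. If $B$ is the block of generation $k$ containing it, set
\[
V_k=v(B),\qquad \mu_k=\tfrac12\bigl(v(B')+v(B'')\bigr),\qquad\Delta_k=|v(B')-v(B'')|,\qquad s_k=s(B).
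\]
Given $B$, the variable $V_{k+1}$ is $\mu_k\pm\Delta_k/2$ with equal probabilities. We have $V_0=0$ and $\Delta_k\le2\mu_k$, and the yield is at most $N\langle V_K\rangle$. The definition of surprise gives
\begin{equation}\label{e.gain}
\mu_k-V_k\le2+\sqrt{s_k\Delta_k}.
\end{equation}

We first show that no route is very surprising. There are at most $N^{10}$ choices of a block, a starting point and three slopes in the allowed ranges. By Corollary \ref{c.test}(a), outside an event of probability $N^{-3}$, all our routes satisfy
\begin{equation}\label{e.max}
s(B)\le CK\quad\text{for every }B.
\end{equation}
For $m=\max_k\langle V_k\rangle$, equations \eqref{e.gain} and \eqref{e.max} give $m\le2K+K\sqrt{2CKm}$. Hence $m\le K^4$ for large $K$.

There are at most $(e(K^4+1))^{2^j}$ ways to choose $2^j$ slopes with average at most $K^4$. So at most $\exp(C2^k\log K)$ plans of depth $k+1$ obey this bound in every generation. For each fixed such plan, Observation \ref{o.indep} and Corollary \ref{c.test}(a) bound the probability of all the required undercuts in generation $k$ by $\exp(-c\sum_Bs(B))$, the sum being over that generation. Thus, outside an event of probability $N^{-3}$ for each $k<K$, this sum is at most $C(2^k\log K+K)$ for all our routes. Dividing by $2^k$ and summing,
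\begin{equation}\label{e.avg}
\sum_{k<K}\langle s_k\rangle\le CK\log K.
\end{equation}

The rest of the proof is deterministic. Define
\[
A=\sum_{k<K}\bigl\langle(\mu_k-V_k)_+\bigr\rangle,\qquad
Q=\sum_{k<K}\Bigl\langle\frac{\Delta_k^2}{1+\mu_k}\,\mathbf 1_{\mu_k\le K^4}\Bigr\rangle.
\]
Telescoping shows that $\langle\mu_k\rangle=\langle V_{k+1}\rangle\le A$, and that $\sum_k\langle(V_k-\mu_k)_+\rangle=A-\langle V_K\rangle$.

Let $\psi$ be the convex function on $[0,\infty)$ with $\psi(0)=0$ and $\psi'(t)=\log(1+\min(t,2K^4))$. Its derivative lies between $0$ and $\beta:=\log(1+2K^4)$. When $\mu_k\le K^4$, its second derivative is at least $1/(2+2\mu_k)$ on $(0,2\mu_k)$. Therefore
\[
\langle\psi(V_{k+1})\rangle-\langle\psi(V_k)\rangle\ge\frac1{16}\Bigl\langle\frac{\Delta_k^2}{1+\mu_k}\,\mathbf 1_{\mu_k\le K^4}\Bigr\rangle-\beta\bigl\langle(V_k-\mu_k)_+\bigr\rangle.
\]
Summing over $k$ and using $\psi(V_K)\le\beta V_K$, we obtain
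\begin{equation}\label{e.Q}
Q\le16\beta A\le CA\log K.
\end{equation}

We now sum \eqref{e.gain}. When $\mu_k>K^4$, equation \eqref{e.max} gives $\sqrt{s_k\Delta_k}\le CK^{-3/2}\mu_k$. These terms contribute at most $CK^{-1/2}A\le A/2$. To the others we apply H\"older's inequality with exponents $2,4,4$, followed by \eqref{e.avg} and \eqref{e.Q}:
\begin{align*}
\frac A2&\le2K+\Bigl(\sum_k\langle s_k\rangle\Bigr)^{1/2}Q^{1/4}\Bigl(\sum_k\langle1+\mu_k\rangle\Bigr)^{1/4}\\
&\le2K+C(K\log K)^{3/4}(1+A)^{1/2}.
\end{align*}
It follows that $A\le C(K\log K)^{3/2}$, and the yield is at most $NA$.
\end{proof}

For $0\le x<N$, each $x$-excursion reaches $N$ with probability at least $1/N$. So, except with probability $Ne^{-N}$, no such level completes more than $N^2$ excursions by time $\tau_N$. Combining Observation \ref{o.toroute} with Lemma \ref{l.upper}, we find that with probability at least $1-N^{-2}$, all increasing subsequences before $\tau_N$ with values in $[2,N-1]$ have length at most $CN(K\log K)^{3/2}$.

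Apply this to the $n$ steps following the first visit to $N/2$. With $R_n=\max_{t\le n}|S_t|$, the strong Markov property gives
\[
\Pr\bigl(R_n\le N/4,\ L_n>CN(K\log K)^{3/2}\bigr)\le N^{-2}.
\]
Sum this over the powers of two $N\ge\sqrt n$, and then use the least of them which is at least $4R_n$. As $R_n\le n$, we get
\[
L_n\le C(R_n+\sqrt n)(\log n\,\log\log n)^{3/2}
\]
with probability at least $1-2/n$. Since $L_n\le n+1$ and $\E R_n\le2\sqrt n$, Theorem \ref{t.simple} follows.\qed

\clearpage
\begin{center}
\textbf{\large Supplement: Other step distributions}
\end{center}
\setcounter{section}{0}
\setcounter{equation}{0}
\renewcommand{\thesection}{S\arabic{section}}
\renewcommand{\theequation}{S\arabic{equation}}

\section{A result for Gaussian steps}

Here we derive Theorem \ref{t.gauss} from our results for simple random walk. Informally, $a$ tied terms of the simple walk are worth about $\sqrt a$ terms once their ties are broken.

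Realize the Gaussian walk as $W(0),W(1),\dots$ for a standard Brownian motion $W$. Put $\sigma_0=0$, and let $\sigma_{t+1}$ be the first time after $\sigma_t$ at which $W$ is at distance $1$ from $W(\sigma_t)$. Then $S_t=W(\sigma_t)$ is a simple random walk. \emph{Piece $t$} is the path $u\mapsto W(\sigma_t+u)-S_t$ for $0\le u\le\sigma_{t+1}-\sigma_t$. Its \emph{level} is $S_t$, and its \emph{offsets} are the values $W(j)-S_t\in(-1,1)$, listed in order, for the integers $j\in(\sigma_t,\sigma_{t+1}]$. Given $S$, the pieces are independent, and their laws depend only on the directions of the corresponding steps.

Since $\sigma_m$ has mean $m$ and variance $O(m)$, both $\E(n-\sigma_{2n})_+$ and $\E(\sigma_{\lfloor n/2\rfloor}-n)_+$ are $O(1)$. It therefore suffices to prove the lower bound for the samples in the first $\lfloor n/2\rfloor$ pieces, and the upper bound for those in the first $2n$ pieces. We may ignore piece $0$, which holds $O(1)$ samples in expectation.

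Let $P_+$ and $P_-$ be the laws of the offsets of an upward and a downward piece, respectively, when the starting time is independent of the piece and uniform modulo $1$.

\begin{observation}\label{o.phase}
For $t\ge1$, given $S$ and pieces $0,\dots,t-2$, the law of the offsets of piece $t$ lies between $cP_\pm$ and $CP_\pm$, the sign being that of the step. Moreover, if $\nu$ is the number of offsets, then for every Borel set $J$,
\begin{equation}\label{e.dens}
\E_{P_\pm}\bigl(e^{\nu/2}\,\#\{\text{offsets in }J\}\bigr)\le C|J|.
\end{equation}
\end{observation}

\begin{proof}
The duration of piece $t-1$ is independent of its direction. It has a continuous density, which is positive on $(0,\infty)$ and at most $Ce^{-cu}$ at $u$. Thus the conditional density of $\sigma_t$ modulo $1$ lies between two positive constants, and $\sigma_t$ is conditionally independent of piece $t$. This gives the first claim.

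For a uniform starting time, the expected number of offsets in $J$, given the piece, is the time the piece spends in $J$. Also, $\nu$ exceeds the duration by at most $1$. So the left side of \eqref{e.dens} is at most $2\int_J\E(e^{(\sigma_1+1)/2}\lambda^y)\,dy$, where $\lambda^y$ is the local time of $W$ at $y$ up to time $\sigma_1$. We finish with the Cauchy--Schwarz inequality, since $\E e^{\sigma_1}<\infty$ (as $1<\pi^2/8$) and $\sup_y\E(\lambda^y)^2<\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.gauss}]
For the lower bound, condition on $S$, and suppose that the event of Lemma \ref{l.lower} holds with $\lfloor n/2\rfloor$ in place of $n$. The $a_x$ pieces selected at level $x$ have indices at least $2$ apart. By Observation \ref{o.phase}, we can generate their offsets in order so that each piece, independently with probability $c$, receives a fresh sample from $P_+$. From each such sample take the first offset in $(0,1)$, if there is one. This gives a Binomial$(a_x,c')$ number of independent variables with a common continuous law.

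For $j$ such variables, the longest increasing and decreasing subsequences have lengths with the same law. By the Erd\H{o}s--Szekeres theorem their product is at least $j$, so each has expectation at least $\sqrt j$. Since $\sqrt j\ge j/\sqrt{a_x}$ for $1\le j\le a_x$, level $x$ contributes an expected $c'\sqrt{a_x}$ terms or more, all with values in $(x,x+1)$. These contributions can be concatenated, and \eqref{e.lower} gives the lower bound.

For the upper bound, again condition on $S$. Let $M$ be the number of levels visited by $S_0,\dots,S_{2n}$, and let $L$ be the length of its longest increasing subsequence. Split an increasing sequence of Gaussian samples into four classes, by the sign of the offset and the parity of the level. Within a class, the level is always the floor of the sample, or always its ceiling. So the pieces used form an increasing subsequence of $S$, and the offsets increase within each level.

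Let $t_x$ be the last index used at a level at most $x$, or $0$ if there is none. Enlarge the collection of pieces to include, for each $x$, all visits to $x$ in $(t_{x-1},t_x]$, and let $a_x$ be their number. The result is still an increasing subsequence of $S$, so $\sum a_x\le L$. Its indices all have the same parity. It is also determined by the vector $(a_x)$, because $t_x$ is the time of the $a_x$th visit to $x$ after $t_{x-1}$. The number of possible collections is thus at most
\[
\binom{L+M}{M}\le\bigl(e(1+L/M)\bigr)^M\le\exp\bigl(M+\sqrt{ML}\bigr).
\]

Fix one collection. Let $Y_x$ be the length of the longest increasing sequence of offsets in its pieces at level $x$, and let $Y=\sum_xY_x$. If a longest sequence meets $j$ pieces, then $Y_x$ is at most their total number of offsets. Hence $e^{Y_x/2}$ is at most the sum of $\prod e^{\nu/2}$ over all ways to choose $j\ge0$ of the $a_x$ pieces, together with one offset from each, so that the chosen offsets increase. The product is over the chosen pieces.

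Multiply these bounds over $x$ and expand. In each term, Observation \ref{o.phase} lets us replace the chosen pieces by independent samples from $P_\pm$, at a cost of a constant factor per chosen piece. The increasing $j$-tuples in $(-1,1)^j$ have volume $2^j/j!$, so \eqref{e.dens} gives
\[
\E\bigl(e^{Y/2}\mid S\bigr)\le\prod_x\sum_{j\ge0}\binom{a_x}{j}\frac{C^j}{j!}\le\prod_xe^{2\sqrt{Ca_x}}\le e^{2\sqrt{CML}}.
\]
Summing over the collections and applying Jensen's inequality, the largest value of $Y$ has conditional expectation at most $C(M+\sqrt{ML})$. Finally, $\E M\le C\sqrt n$ and $\E\sqrt{ML}\le\sqrt{\E M\,\E L}$, so Theorem \ref{t.simple} gives the upper bound.
\end{proof}

\section{A result for general steps}

For a general step $X$ we have no exact description of the excursions. Instead we compare occupation times on neighboring scales, using a discrete form of Tanaka's formula and the following inequality of Freedman \cite{Fre}.

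\begin{theorem}\label{t.freedman}
Let $M$ be a finite sum of martingale differences bounded by $D$ in absolute value, and let $V$ be the sum of their conditional variances. For $a,v>0$,
\[
\Pr(M\ge a,\ V\le v)\le\exp\Bigl(-\frac{a^2}{2(v+Da)}\Bigr).
\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{t.general}]
Rescale so that $\E|X|=3$, and put $h(z)=\E|z+X|-|z|$. Then $0\le h\le3$, and $h\ge1$ on $[-1,1]$. Write $J_z$ for the random segment with endpoints $z$ and $z+X$. As $\E X=0$, for $u\ne z$ we have
\[
h(z-u)=2\E\bigl(|z+X-u|\,\mathbf 1_{u\in J_z}\bigr).
\]
Integrating shows that, for every interval $B$,
\begin{equation}\label{e.h}
\int_{\mathbb R}h=\E X^2,\qquad\int_Bh(z-u)\,du\ge\E|B\cap J_z|^2.
\end{equation}
For an interval $I$ of times in $\{0,\dots,n\}$, define
\[
\Lambda(B,I)=\frac1{|B|}\sum_{t\in I}\int_Bh(S_t-u)\,du.
\]

Let $B$ have length $b\ge2$, let $B_1$ be either of its halves, and set
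\[
\phi(z)=\frac2b\int_{B_1}|z-u|\,du-\frac1b\int_B|z-u|\,du.
\]
Then $|\phi|\le b$ and $|\phi'|\le2\cdot\mathbf 1_B$, while
\[
\Lambda(B_1,I)-\Lambda(B,I)=\sum_{t\in I}\bigl(\E(\phi(S_{t+1})\mid S_t)-\phi(S_t)\bigr).
\]
Up to a telescoping error of at most $2b$, the right side is the sum of the martingale differences $\E(\phi(S_{t+1})\mid S_t)-\phi(S_{t+1})$. These are bounded by $2b$. By \eqref{e.h}, their conditional variances sum to at most $4b\Lambda(B,I)\le12b(n+1)$.

Apply Theorem \ref{t.freedman} with $v=1,2,4,\dots$, up to this last bound. We take a union bound over these $v$, over all $I$, and over all dyadic intervals $B\subseteq[-2n,2n]$ of length at least $2$, with both choices of $B_1$. There are polynomially many cases. So with probability at least $1-1/n$, all of them satisfy
\begin{equation}\label{e.compare}
\Lambda(B_1,I)\le\Lambda(B,I)+C\sqrt{b\,\Lambda(B,I)\log n}+Cb\log n.
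\end{equation}
Let $R$ be the least power of two exceeding both $\sqrt n$ and $\max_{t\le n}|S_t|$. Doob's inequality gives $\E R\le C\sqrt n$ and $\Pr(R>2n)\le C/n$. Assume that $R\le2n$ and that \eqref{e.compare} holds.

Take a longest increasing subsequence. Partition $\{0,\dots,n\}$ into consecutive, possibly empty, intervals $I_x$, for $-R\le x<R$, so that its terms with values in $[x,x+1)$ occur during $I_x$. For a dyadic interval $B\subseteq[-R,R)$, let $I_B$ be the union of the $I_x$ with $x\in B$. For $0\le k\le\log_2R$, put
\[
F_k=\sum_{|B|=2^k}\Lambda(B,I_B).
\]
Then $F_0\ge L_n$, since $h\ge1$ on $[-1,1]$. At the other end, $F_{\log_2R}\le(n+1)\E X^2/R\le CR$ by \eqref{e.h}.

Now sum \eqref{e.compare}, with $I=I_{B_1}$, over the $4R/2^k$ dyadic intervals $B_1$ of length $2^{k-1}$. Since $\Lambda(B,I)$ is additive in $I$, the Cauchy--Schwarz inequality gives
\[
F_{k-1}\le F_k+C\sqrt{F_kR\log n}+CR\log n,
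\qquad\text{so}\qquad
\sqrt{F_{k-1}}\le\sqrt{F_k}+C\sqrt{R\log n}.
\]
Adding these $O(\log n)$ inequalities yields $L_n\le CR(\log n)^3$. The excluded events have probability $O(1/n)$ and $L_n\le n+1$, so taking expectations completes the proof.
\end{proof}

\end{document}
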